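\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheoremstyle{numbered}{\baselineskip}{\topsep}{}{0pt}{}{.}{5pt plus 1pt minus 1pt}{}
\theoremstyle{numbered}
\newtheorem{say}[teo]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\codim}{\operatorname{codim}}
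\newcommand{\Std}{\operatorname{Std}}

\begin{document}

\title[Moduli of generalized Prym varieties]{The number of moduli of generalized Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of moduli of the abelian varieties that are cut out of the Jacobian of a Galois cover by the group algebra. The bound does not depend on the group or on the cover: a simple variety of this kind of dimension $g\geq 7$ has at most $\max\{3g,2g+13\}$ moduli. This is sharp for $g\geq 13$. It follows that the very general abelian variety of dimension $g$ arises in this way if and only if $g\leq 6$. Thus the uniformizations of $\A_g$ by Jacobians, by Prym varieties and by $W(E_6)$-covers have no analogue in higher dimension, for any finite group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the size of the families of abelian varieties that can be obtained from Galois covers of curves.

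Let $G$ be a finite group acting on a smooth complex projective curve $C$. Every element of $\Z[G]$ defines an endomorphism of the Jacobian $JC$. We call \emph{generalized Prym variety} any abelian variety isogenous to the image of such an endomorphism, for some $G$ and some $C$. There is no restriction on $G$, on the genus of $C$ or on the genus of $C/G$. Passing to Galois closures, one sees that this class contains the Prym variety of an arbitrary cover $X\to Y$, and more generally the image in $JX$ of any correspondence supported on $X\times_YX$. It contains the varieties attached to Weyl groups by Kanev and Donagi \cite{Kan,Don,LP} and the factors of the group algebra decomposition of Lange and Recillas \cite{LR}.

Let $\A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$. Its general point is
\begin{enumerate}
\item a Jacobian, if $g\leq 3$;
\item the Prym variety of an \'etale double cover, if $g\leq 5$ (Wirtinger, see \cite{Bea});
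\item the Prym--Tyurin variety of a $W(E_6)$-cover of the line, if $g=6$.
\end{enumerate}
The last statement was conjectured by Kanev and proved by Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO}. We prove that the list cannot be continued.

\begin{say}
The families of $G$-covers of the line of given topological type were constructed by Gonz\'alez-D\'iez and Harvey \cite{GDH}. Ghigi and Tamborini \cite{GT} gave an explicit construction, with a view to the associated variation of Hodge structure. The base of such a family is a finite \'etale cover of $\M_{0,n}$. If it were always unirational, it could not dominate $\A_g$ for $g\geq 7$, since $\A_g$ is then of general type \cite{Mum}. But, as stressed in \cite{GT}, unirationality fails for non-abelian groups. So birational geometry gives no obstruction, and one has to bound the rank of the period map itself.

This rank is also what matters when one looks for Shimura varieties among families of Galois covers or of their Prym varieties \cite{FGP,CFGP}. The monodromy of these variations has been studied for arbitrary groups in \cite{LLS}. We know of no earlier bound on the rank that is linear in the dimension of the piece and valid for all groups.
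\end{say}

\begin{say}
Here is the idea of the proof. Let $V$ be an irreducible representation of $G$ of dimension $r$, and let $N$ be its multiplicity in $H^1(C,\C)$. The difficult case is $C/G=\PP^1$. If $V$ is non-trivial and $x_1,\dots,x_n$ are the local monodromies, then
\[
N=\sum_{i=1}^n\codim V^{x_i}-2r .
\]
The cover has $n-3$ moduli. Since $r$ is arbitrary, $n$ is not bounded in terms of $N$: a curve of given genus has simply branched maps to $\PP^1$ of every large degree. In this example, however, the Hodge structure is carried by an intermediate curve with few moduli. We show that this always happens.

One reduces at once to the case where $V$ is primitive. If $n$ is large compared to $N$, some $x_i$ fixes a subspace of codimension at most $r/12$, or is a reflection. We prove that the elements of the first kind in a primitive group lie in a product of symmetric groups. We then compare $V$ with the permutation action of these symmetric groups, where the Riemann--Hurwitz formula is available. The outcome is that $n\leq\max\{N+16,30\}$, unless the Hodge structure comes from a representation of smaller dimension on an intermediate curve. The value $N+16$ is attained by $W(E_8)$.
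\end{say}

\begin{say}
The inequality $N\geq0$ is Scott's inequality \cite{Sco}. For permutation representations, the study of covers with small $N$ is the programme of Guralnick and Thompson \cite{GTh,FM}. The closest relative of our result is the work of Guralnick and Shareshian \cite{GSh} on the covers of the line whose source is a general curve. Elements of linear groups with a large eigenspace are studied in \cite{Glu,GSa,GTi}. We need an explicit constant which we have not found there; for instance Gluck's bound $19/20$ on character ratios gives $1/40$ in place of $1/12$. We obtain it from an averaged form of the commutator estimate used by Bieberbach and Frobenius to prove Jordan's theorem, combined with the bounds of Burness and Guralnick \cite{BG} on fixed point ratios. The classification of finite simple groups enters only through \cite{BG}.
\end{say}

\begin{say}
The plan is the following. Section \ref{sec:isotypic} fixes the notation. Section \ref{sec:symmetric} contains some estimates for representations of symmetric groups. In Sections \ref{sec:quasisimple} and \ref{sec:primitive} we describe the elements with a large fixed space, first in the normalizer of a quasisimple group and then in any primitive group. Section \ref{sec:standard} treats twists of the standard representation, and Section \ref{sec:branch} bounds the number of branch points in general. In Section \ref{sec:moduli} we deduce our main result, which reads as follows.
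\end{say}

\begin{teo}\label{main}
\mbox{}
\begin{enumerate}
\item Let a finite group $G$ act faithfully on a curve $C$. Let $V$ be an irreducible complex representation of $G$, and let $N$ be its multiplicity in $H^1(C,\C)$. Then there are subgroups $K\trianglelefteq H\subset G$ with $V^K\neq0$ such that, if $h$ is the genus of $C/H$ and $n$ is the number of branch points of $C/K\to C/H$, one of the following holds:
\begin{enumerate}
\item $H/K$ is cyclic and $3h-3+n\leq 3N/2$;
\item $3h-3+n\leq\max\{N+13,27\}$.
\end{enumerate}
\item A simple generalized Prym variety of dimension $g\geq7$ can be defined over a field of transcendence degree at most
\[
\max\{3g,\ 2g+13\}
\]
over $\Q$. For $g\geq13$ the bound is attained by Prym varieties of \'etale double covers.
\item The very general principally polarized abelian variety of dimension $g$ is a generalized Prym variety if and only if $g\leq6$.
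\item In any family of curves with a $G$-action, the period map of $(H^1(C,\C)\otimes V)^G$ has rank at most $\max\{3N/2,N+13,27\}$. If $N\geq18$, it can be dominant only if the period domain (see \ref{domains}) is a complex ball or a point.
\end{enumerate}
\end{teo}

The number $2g+13$ is the dimension of the Hurwitz space of $W(E_8)$-covers of the line with $2g+16$ reflections as local monodromies. For $g=7$ it equals $27$, one less than $\dim\A_7$.

\begin{say}
Some related questions are not addressed here. We do not prove that the bound in (2) is attained for $7\leq g\leq12$. We say nothing about abelian varieties over $\overline{\Q}$, nor about powers of the very general abelian variety; for Jacobians these problems are solved in \cite{CO,Tsi} and \cite{dGFS}. Finally, every principally polarized abelian variety is a Prym--Tyurin variety in the wide sense \cite[\S12.2]{BL}. There is no conflict with (3), because the correspondences used there need not be supported on a fibre product $X\times_YX$.
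\end{say}

\section{Isotypic components}\label{sec:isotypic}

\begin{say}\label{delta}
Groups are finite. Unless otherwise stated, representations are complex and carry an invariant Hermitian product. Let $V$ be a representation of dimension $r$ with character $\chi$. For a group element $x$ we set
\[
\nu(x)=\nu_V(x):=\codim V^x,\qquad \delta(x)=\delta_V(x):=\nu(x)/r .
\]
We denote by $\Pi_x$ the orthogonal projection onto $(V^x)^\perp$. We will use freely that $\delta(xy)\leq\delta(x)+\delta(y)$, that $\delta(x^j)\leq\delta(x)$, and that $\operatorname{Re}\chi(x)/r\geq1-2\delta(x)$. If $x$ has an eigenspace of codimension $\varepsilon r$, then $\delta([x,y])\leq2\varepsilon$ for every $y$. If a tensor product $x\otimes y$ has an eigenspace of relative codimension $\varepsilon$, then $x$ has one of relative codimension at most $\varepsilon$.

If $V$ is irreducible, Schur's lemma shows that the average of the conjugates of an operator $B$ is the scalar $\tr(B)/r$.

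If $x$ permutes a finite set, its index $\ind(x)$ is the number of points minus the number of cycles. Averaging over the powers of $x$, one finds that $\nu(x)$ is the mean of $r-\chi(x^j)$ and that $\ind(x)$ is the mean number of points moved by $x^j$.
\end{say}

\begin{say}
Let $G$ act faithfully on a curve $C$. Let $h$ be the genus of $C/G$, and let $x_1,\dots,x_n\in G-\{1\}$ be the local monodromies at the branch points. For a representation $V$ of $G$ we set
\[
\HH(G,V):=(H^1(C,\C)\otimes V)^G,\qquad N(G,V):=\dim\HH(G,V).
\]
The space $\HH(G,V)$ inherits the Hodge decomposition. If $V$ is irreducible, $N(G,V)$ is the multiplicity of $V$ in $H^1(C,\C)$, because $H^1(C,\C)$ is self-dual. Computing the Euler characteristic from an equivariant triangulation of $C$ gives
\begin{equation}\label{euler}
N(G,V)=(2h-2)\dim V+\sum_{i=1}^n\nu_V(x_i)+2\dim V^G.
\end{equation}
If $U$ is a representation of a subgroup $H$, Frobenius reciprocity gives
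\begin{equation}\label{shapiro}
N(G,\Ind_H^GU)=N(H,U).
\end{equation}
By Riemann's Existence Theorem and \eqref{euler}, any generators $x_1,\dots,x_n$ of a finite group $G$ with $x_1\cdots x_n=1$ satisfy Scott's inequality
\begin{equation}\label{scott}
\sum_{i=1}^n\nu_V(x_i)\geq2\codim V^G.
\end{equation}
\end{say}

\section{Symmetric groups}\label{sec:symmetric}

This section provides estimates for $\delta$ that hold uniformly in all representations of $S_m$. Throughout, $m\geq9$.

\begin{say}\label{cd}
Let $W$ be a non-trivial irreducible representation of $S_m$ and let $t$ be a transposition. Set $\tau:=\delta(t)$ and $\nu:=\nu(t)$. We define two more invariants $c$ and $d$ of $W$. If $t'$ is a transposition disjoint from $t$, then $\Pi_t\Pi_{t'}$ is a projection, and we denote its rank by $d\nu$. If $t'$ has exactly one point in common with $t$, then $\langle t,t'\rangle=S_3$. Let $c\nu$ be the multiplicity in $W$ of the sign of $S_3$. The two-dimensional representation then has multiplicity $(1-c)\nu$. Hence in this case
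\begin{equation}\label{overlap}
\tr(\Pi_t\Pi_{t'})=\frac{1+3c}{4}\,\nu,\qquad \|\Pi_t\Pi_{t'}\|_1=\frac{1+c}{2}\,\nu,\qquad \delta(tt')=2(1-c)\tau ,
\end{equation}
where $\|\cdot\|_1$ is the trace norm.
\end{say}

\begin{lemma}\label{lem:d}
We have
\[
c\leq d\leq D(\tau):=\frac{m\big((m-1)\tau-1\big)}{(m-2)(m-3)} .
\]
In particular $\tau\geq1/(m-1)$. If $\tau\leq1/4$, then $d\leq\tau$. If $1/4\leq\tau\leq1/2$, then a $3$-cycle has $\delta>1/3$.
\end{lemma}

\begin{proof}
The irreducible representations of $S_4$ containing the sign of $S_3$ are those of shape $(2,1,1)$ and $(1^4)$. Each contains it once, and each has a non-zero vector on which both $(12)$ and $(34)$ act as $-1$. So $c\leq d$.

The sum of the $\Pi_{t'}$ over all transpositions is the scalar $\binom m2\tau$. Multiply by $\Pi_t$, take the trace and use \eqref{overlap}. We get
\[
\binom m2\tau\ \geq\ 1+\frac{2(m-2)}4+\binom{m-2}2d ,
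\]
that is $d\leq D(\tau)$. The inequality $D(\tau)\leq\tau$ is equivalent to $(4m-6)\tau\leq m$, so it holds for $\tau\leq1/4$. Finally, a $3$-cycle has $\delta\geq2\tau(1-D(\tau))$. This is a concave function of $\tau$. It is at least $3/8$ at $\tau=1/4$, and at least $5/14$ at $\tau=1/2$.
\end{proof}

\begin{say}\label{nonstd}
The standard representation $\Std$, of dimension $m-1$, has $\tau=1/(m-1)$ and $d=0$. If $W$ is neither trivial nor standard, then $\tau\geq2/m$. Indeed its shape is dominated by $(m-2,2)$, which has $\tau=2/m$, and the normalized character of a transposition is monotone for the dominance order \cite{DS}. If moreover $\tau\leq1/2$, then $\dim W\geq m(m-3)/2$ by \cite{Ras}, so $\nu\geq m-3$.
\end{say}

\begin{say}
Now let $\Sigma=\prod_jS_{m_j}$ act on a multiple $V$ of $\bigotimes_jW_j$, where $W_j$ is a non-trivial irreducible representation of $S_{m_j}$ with invariant $\tau_j$. We define the \emph{weight} of $\sigma=(\sigma_j)\in\Sigma$ as
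\[
w(\sigma):=\sum_j\tau_j\ind(\sigma_j).
\]
\end{say}

\begin{lemma}\label{lem:weight}
If $\tau_j\leq1/4$ for all $j$, then $w(\sigma)-w(\sigma)^2\leq\delta(\sigma)\leq w(\sigma)$.
\end{lemma}

\begin{proof}
Up to conjugation, $\sigma$ is a product of distinct simple reflections $s_1,\dots,s_q$ of the Coxeter group $\Sigma$, and $w:=w(\sigma)=\sum_i\delta(s_i)$. This gives the upper bound.

Choose at random a standard tableau of the shape of $W_j$, independently for each $j$. Let $E_i$ be the event that $s_i$ is a descent. By Young's rule, for any set of simple reflections, the relative dimension of their common fixed space is the probability that none of them is a descent (cf.\ \cite{Sol}). So $E_i$ has probability $\delta(s_i)$. For $i\neq k$, the probability of $E_i\cap E_k$ is $\delta(s_i)\delta(s_k)$ if the two reflections lie in different factors. If they lie in the same factor, it is $d\tau$ when they commute and $c\tau$ otherwise. By Lemma \ref{lem:d} it is always at most $\delta(s_i)\delta(s_k)$. Hence $\bigcup_iE_i$ has probability at least $w-w^2/2$. This probability is the relative codimension of the fixed space of $\langle s_1,\dots,s_q\rangle$. Applying \eqref{scott} to $s_1,\dots,s_q,\sigma^{-1}$ we get $w+\delta(\sigma)\geq2w-w^2$.
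\end{proof}

\begin{lemma}\label{lem:gap}
Assume that $\tau_j<1/8$ for all $j$. Suppose that $\sigma\in\Sigma$ has an eigenspace of relative codimension at most $1/9$. Then this eigenspace is $V^\sigma$, and $w(\sigma)\leq\frac76\delta(\sigma)$. If $\sigma\neq1$, then $\delta(\sigma)\geq\min_j\tau_j$.
\end{lemma}

\begin{proof}
For every $\rho\in\Sigma$ we have $\delta([\sigma,\rho])\leq2/9$. By Lemma \ref{lem:weight}, $w([\sigma,\rho])$ does not lie in the open interval $(1/3,2/3)$. Multiplying $\rho$ by a transposition changes this weight by less than $1/4$. Starting from $\rho=1$, we conclude that $w([\sigma,\rho])\leq1/3$ for all $\rho$.

Suppose that $\sigma_j$ moves $s>0$ points. A random conjugate of $\sigma_j$ agrees with $\sigma_j$ at a given one of these points with probability at most $1/(m_j-1)$. Since $s/(m_j-1)<2$, some conjugate agrees with $\sigma_j$ at no more than one of them. So there is $\rho_j$ such that $[\sigma_j,\rho_j]$ moves at least $s-1$ points, and then
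\[
\ind([\sigma_j,\rho_j])\geq(s-1)/2\geq\ind(\sigma_j)/2 .
\]
It follows that $w(\sigma)\leq2/3$. Thus $\delta(\sigma)\leq2/3$, and the given eigenspace must be $V^\sigma$. Now $w-w^2\leq1/9$ and $w\leq2/3$ force $w\leq1/7$. Hence $\delta(\sigma)\geq\frac67w(\sigma)$. The last statement is clear if $\sigma$ is a transposition. Otherwise it follows from $w(\sigma)\geq2\min_j\tau_j$.
\end{proof}

\section{Small elements and quasisimple groups}\label{sec:quasisimple}

\begin{defin}
An element $x$ of a finite linear group is \emph{small} if $0<\delta(x)\leq1/12$.
\end{defin}

In this section $L\subset\GL(W)$ is an irreducible quasisimple group, and $\Gamma\subset\GL(W)$ is a finite group containing $L$ as a normal subgroup. We set $r=\dim W$. The centralizer of $L$ consists of scalars. So $\Gamma$ modulo its scalars is almost simple, with socle $L/Z(L)$. We use the following result, which is read off from \cite[Corollary 3 and Table 1]{BG}.

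\begin{teo}[Burness--Guralnick]\label{bg}
Consider an almost simple primitive permutation group whose socle is not isomorphic to an alternating group. The proportion of points fixed by an element of prime order $p$ is at most $\phi_p$, where $\phi_2=4/7$, $\phi_3=5/14$ and $\phi_p=2/9$ for $p\geq5$.
\end{teo}

\begin{lemma}\label{lem:commute}
Assume that $L/Z(L)$ is not alternating. Let $t\in\Gamma$ be a non-scalar element of prime order $p$, and let $z\in L\langle t\rangle$ be non-scalar. Among the conjugates $z'$ of $z$ in $L\langle t\rangle$, the proportion of those for which $[t,z']$ is not scalar is at least $1-\phi_p$.
\end{lemma}

\begin{proof}
Let $\bar\Gamma$ be $L\langle t\rangle$ modulo its scalars. It acts by conjugation on the class of the image of $z$, which has more than one element. We must bound the proportion of fixed points of $t$, so we may assume that there is one. Then $L$ is transitive on the class. The action of $\bar\Gamma$ on a maximal system of blocks is primitive. It is faithful, since the socle acts non-trivially. Passing to blocks does not decrease the proportion of fixed points, so Theorem \ref{bg} applies.
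\end{proof}

\begin{lemma}\label{lem:odd}
Assume that $L/Z(L)$ is not alternating, and let $t\in\Gamma$ have prime order $p$. If $p=3$, then $\delta(t)\geq3/28$. If $p\geq5$, then $\delta(t)\geq7/45$.
\end{lemma}

\begin{proof}
We may assume that $t$ is not scalar. Let $\|\cdot\|$ be the Hilbert--Schmidt norm. Choose a non-scalar $z\in L\langle t\rangle$ with $\|z-1\|$ minimal. Let $z'$ be a conjugate of $z$ in this group. Set $B:=z'-1$ and $\Pi:=\Pi_t$. The average $B_0$ of the operators $t^jBt^{-j}$ is the orthogonal projection of $B$ onto the commutant of $t$. Since $(1-\Pi)B(1-\Pi)$ commutes with $t$, we have
\[
\sum_{j=1}^{p-1}\|[t^j,z']-1\|^2=\sum_{j=1}^{p-1}\|t^jBt^{-j}-B\|^2=2p\|B-B_0\|^2\leq2p\big(\|\Pi B\|^2+\|B\Pi\|^2\big).
\]
By Schur's lemma, the average of the right hand side over $z'$ is $4p\,\delta(t)\|z-1\|^2$. If $[t,z']$ is not scalar, then no $[t^j,z']$ with $0<j<p$ is scalar, and the left hand side is at least $(p-1)\|z-1\|^2$. Lemma \ref{lem:commute} gives $(p-1)(1-\phi_p)\leq4p\,\delta(t)$, and the statement follows.
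\end{proof}

\begin{prop}\label{prop:alt}
If $\Gamma$ contains a small element, then $L/Z(L)$ is an alternating group.
\end{prop}

\begin{proof}
Assume not. Choose $t\in\Gamma-\{1\}$ with $\nu:=\nu(t)$ minimal, so that $\nu\leq r/12$. We may take $t$ of prime order. By Lemma \ref{lem:odd} it is an involution. By the same lemma, elements of order $3$ have $\nu(\cdot)\geq\frac97\nu$, and elements of prime order $p\geq5$ have $\nu(\cdot)\geq\frac{28}{15}\nu$.

Let $t'$ be a conjugate of $t$ in $L\langle t\rangle$ and set $y:=tt'$. Let $T(t')\in\Q$ be the mean of the Galois conjugates of the algebraic number $\tr(\Pi_t\Pi_{t'})$. By Schur's lemma the average of $T(t')$ over $t'$ is $\nu^2/r$.

Decompose $W$ under the dihedral group $\langle t,t'\rangle$. Let $b_k$, for $k\geq3$, be the number of two-dimensional irreducible summands on which $y$ has order $k$, and set $b:=\sum b_k$. Let $a$ be the number of one-dimensional summands on which $t=t'=-1$. Since $\nu(t)=\nu(t')=\nu$, there are $2(\nu-a-b)$ one-dimensional summands on which $y=-1$. On a two-dimensional summand, $\Pi_t\Pi_{t'}$ has trace $(2+\zeta+\zeta^{-1})/4$, where $\zeta^{\pm1}$ are the eigenvalues of $y$. Hence
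\[
T(t')=a+\sum_{k\geq3}b_k\,\omega_k,\qquad \omega_k:=\frac12\Big(1+\frac{\mu(k)}{\varphi(k)}\Big),
\]
where $\mu$ and $\varphi$ are the M\"obius and Euler functions. We have $\omega_k\geq1/4$ for all $k\geq3$. If $k\neq3$ and $k$ has no prime factor $p\geq5$, then $\omega_k\geq1/2$. In particular $T(t')\geq0$.

We claim that
\begin{equation}\label{claimT}
T(t')\geq\tfrac{11}{56}\,\nu\qquad\text{whenever } [t,t']=y^2\neq1 .
\end{equation}
Notice that an element of odd order of $\langle y\rangle$ acts trivially on the one-dimensional summands. If the order of $y$ has a prime factor $p\geq5$, we get $2b\geq\frac{28}{15}\nu$, so $T\geq b/4\geq\frac7{30}\nu$, which is enough. Assume that there is no such factor. Then $T\geq a+b/2-b_3/4$.

If $b_3=0$, then $2b=\nu(y^2)\geq\nu$ gives $T\geq\nu/4$. If $b_3>0$, then $\langle y\rangle$ contains an element of order $3$, so $b\geq\frac9{14}\nu$. Moreover
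\[
\nu(y^3)=2(b-b_3)+2(\nu-a-b)=2(\nu-a-b_3),
\]
and this number is either $0$ or at least $\nu$. In the first case $T\geq a+b_3/4\geq\nu/4$. In the second case $b_3\leq\nu/2$, so $T\geq(\frac9{28}-\frac18)\nu=\frac{11}{56}\nu$. This proves \eqref{claimT}.

By Lemma \ref{lem:commute}, \eqref{claimT} applies to at least $3/7$ of the conjugates $t'$. Averaging, we obtain
\[
\frac\nu r\geq\frac37\cdot\frac{11}{56}=\frac{33}{392}>\frac1{12},
\]
a contradiction.
\end{proof}

\begin{prop}\label{prop:light}
If $\Gamma$ contains a small element $x$, then $L\cong A_m$ with $m\geq9$, and $W$ is the restriction of a representation of $S_m$ with $\tau<1/8$.
\end{prop}

\begin{proof}
We know that $L/Z(L)\cong A_m$. Suppose that $m\leq8$. Then $|\Aut A_m|$ is a product of at most $11$ primes. So, modulo scalars, the normal closure of $x$ is generated by at most $11$ conjugates of $x$. The derived subgroup of the group generated by these conjugates contains $L$. On the other hand they have a common non-zero fixed vector, as $11\delta(x)<1$. This is absurd, so $m\geq9$. In particular $L$ is $A_m$ or its double cover, and $x$ acts on $A_m$ as a permutation $\sigma\neq1$.

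The commutator of $\sigma$ with a suitable $3$-cycle is a permutation $\sigma'\neq1$ moving at most $6$ points. Take a $3$-cycle formed by one point moved by $\sigma'$ and two points fixed by $\sigma'$. Its commutator with $\sigma'$ is a $3$-cycle. Lifting these commutators, we find $y\in L$ over a $3$-cycle with $\delta(y)\leq4\delta(x)\leq1/3$.

If $L$ is the double cover, the preimage of $A_4$ is $\SL_2(\mathbb{F}_3)$, and its centre acts on $W$ as $-1$. So $W$ restricts to a sum of two-dimensional irreducible representations, and $y$ is scalar on none of them. This gives $\delta(y)\geq1/2$, a contradiction. Hence $L=A_m$.

Let $\widetilde W$ be an irreducible representation of $S_m$ containing $W$. Twisting by the sign, we may assume $\tau\leq1/2$. A $3$-cycle has the same $\delta$ on $W$ and on $\widetilde W$, so $\tau<1/4$ by Lemma \ref{lem:d}. Then $\widetilde W$ is not isomorphic to its twist by the sign, and therefore $\widetilde W=W$.

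Now $x$ is a scalar multiple of $\sigma$. If $t$ is a transposition not commuting with $\sigma$, then $[\sigma,t]=[x,t]$ has weight $2\tau<1/2$. Lemma \ref{lem:weight} gives $2\tau-4\tau^2\leq1/6$, whence $\tau<1/8$.
\end{proof}

\section{Small elements and primitive groups}\label{sec:primitive}

\begin{say}
In this section $G\subset\GL(V)$ is \emph{primitive}, i.e.\ $V$ is irreducible and is not induced from a proper subgroup. We set $r=\dim V$. We recall some standard facts, see \cite[Ch.~11]{Asc} for the generalized Fitting subgroup. By Clifford's theorem, the restriction of $V$ to a normal subgroup is isotypic. In particular abelian normal subgroups consist of scalars. The \emph{components} of $G$, i.e.\ its quasisimple subnormal subgroups, commute with each other. As a representation of their product, $V$ is a multiple of $\bigotimes_LW_L$, where $W_L$ is a faithful irreducible representation of the component $L$. An element of $G$ centralizing all the components and the Fitting subgroup $F$ lies in the centre of the generalized Fitting subgroup, so it is scalar.
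\end{say}

\begin{defin}
A component $L$ is \emph{light} if $L\cong A_m$ with $m\geq9$ and $W_L$ extends to a representation of $S_m$ with $\tau<1/8$.
\end{defin}

This extension is unique. Let $\Sigma=\prod_jS_{m_j}\subset\GL(V)$ be the product of the symmetric groups attached to the light components, and let $A=\prod_jA_{m_j}\subset G$. The group $G$ normalizes $\Sigma$, so $G^+:=G\Sigma$ is again finite and primitive.

\begin{prop}\label{prop:structure}
Let $x\in G^+$.
\begin{enumerate}
\item If $\delta(x)\leq1/9$, then $x$ acts on $A$ as conjugation by an element $\sigma\in\Sigma$ with $w(\sigma)\leq\frac76\delta(x)$.
\item If $x$ is small, then $x\in\Sigma$ and $\delta(x)\geq\min_j\tau_j$.
\end{enumerate}
\end{prop}

\begin{proof}
First we check that $G$ and $G^+$ have the same light components. The groups $A_{m_j}$ are clearly components of $G^+$. Any other component $L$ of $G^+$ centralizes $A$. So it lies in $G_0\Sigma$, where $G_0\subset G$ is the subgroup normalizing every $S_{m_j}$. Since $G_0$ acts on $\Sigma$ by inner automorphisms, the derived subgroup of $G_0\Sigma$ lies in $G_0A\subset G$. As $L$ is perfect, it is a component of $G$. Thus we may assume that $G=G^+$.

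Let $\delta(x)\leq1/9$ and suppose that $x$ does not normalize some component $L$. For $y\in L$, the elements $xyx^{-1}$ and $y^{-1}$ act on different tensor factors. Hence
\[
\chi([x,y])/r=|\chi_{W_L}(y)|^2/(\dim W_L)^2 .
\]
The average over $y$ is $1/(\dim W_L)^2\leq1/4$. But $\delta([x,y])\leq2/9$ gives $\chi([x,y])/r\geq5/9$. So $x$ normalizes every component.

It follows that $x$ acts on $A$ as some $\sigma\in\Sigma$. Then $x=\sigma\otimes z$ with respect to the decomposition $V=(\bigotimes_jW_j)\otimes V_0$. By \ref{delta}, $\sigma$ has an eigenspace of relative codimension at most $\delta(x)$. Lemma \ref{lem:gap} now gives (1).

Assume that $x$ is small. We show that it centralizes $F$. If $F$ had nilpotency class at least $3$, the next to last non-trivial term of its lower central series would be abelian, normal in $G$ and not scalar. So all commutators in $F$ are scalar. A non-scalar $y\in F$ is not central in $F$, so it is conjugate to $\lambda y$ for some scalar $\lambda\neq1$. Therefore every $y\in F-\{1\}$ has $\delta(y)\geq1/2$. Since $\delta([x,y])\leq1/6$, we get $[x,y]=1$ for all $y\in F$.

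Next let $L$ be a component not centralized by $x$. Write $V=W_L\otimes V'$ and $x=x_L\otimes x'$. By \ref{delta} we can rescale $x_L$ so that $\delta(x_L)\leq1/12$. Then $x_L$ has finite order, because one of its powers is a scalar with eigenvalue $1$. Proposition \ref{prop:light}, applied to $L\langle x_L\rangle$, shows that $L$ is light.

So $x$ centralizes $F$ and all the components that are not light. The same holds for $\sigma$, which lies in the algebra generated by $A$. Therefore $\sigma^{-1}x$ centralizes $F$ and all the components, and it is scalar. By Lemma \ref{lem:gap} this scalar is $1$, and $\delta(x)\geq\min_j\tau_j$.
\end{proof}

\begin{say}\label{omega}
Let $J$ be a $G$-conjugacy class of light components. Its members have the same invariants $m,\tau,d$. The group $G$ acts transitively on the disjoint union $\Omega$ of the $|J|$ sets of $m$ points which they permute. We denote by $\ind_\Omega$ the index for this action, and we set
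\[
\eta:=\max\Big\{\tau,\ \frac1{m-1}+d\Big\}.
\]
The next lemma says that $\delta$ is almost as large as the normalized index, for all elements of $G$.
\end{say}

\begin{lemma}\label{lem:index}
For every $x\in G$ we have $\delta(x)\geq(1-\eta)\ind_\Omega(x)/|\Omega|$.
\end{lemma}

\begin{proof}
For $y\in G$ let $\pi(y)$ be the proportion of points of $\Omega$ moved by $y$. Averaging over the powers of $x$ as in \ref{delta}, we see that it is enough to prove
\begin{equation}\label{charbound}
|\chi(y)|/r\leq1-(1-\eta)\pi(y).
\end{equation}
Let $t$ run over the transpositions of the factors of $\Sigma$ in $J$. The average of the $\Pi_t$ commutes with $G$, so it is the scalar $\tau$. Hence $\chi(y)/r$ is the average of $\tr(y\Pi_t)/\nu$, where $\nu:=\tau r$. Setting $t':=yty^{-1}$ we have
\[
|\tr(y\Pi_t)|=|\tr(\Pi_t\Pi_{t'}y)|\leq\|\Pi_t\Pi_{t'}\|_1 .
\]
We bound the average of $\|\Pi_t\Pi_{t'}\|_1/\nu$ over each factor $S_m$ separately. If $y$ does not normalize the factor, then it moves all its $m$ points, and every term equals $\tau\leq\eta$.

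Suppose that $y$ normalizes the factor, fixing $f$ of its points and moving $s=m-f$. By \ref{cd} and Lemma \ref{lem:d}, a term is $1$ if $t'=t$, at most $(1+d)/2$ if $t$ and $t'$ have one point in common, and $d$ if they are disjoint. The $\binom f2$ pairs of fixed points are of the first kind. The $fs$ mixed pairs are of the second kind. A pair of moved points is of the third kind, unless it has the form $\{a,ya\}$. Each $2$-cycle of $y$ gives one such pair, of the first kind. Each cycle of length $\ell\geq3$ gives $\ell$ such pairs, of the second kind. So the sum of the terms is at most
\[
\binom f2+\frac{fs+s}2+d\Big(\frac{fs}2+\binom s2\Big)=\binom m2\Big(1-\frac sm+\frac sm\Big(\frac1{m-1}+d\Big)\Big).
\]
Averaging over the factors gives \eqref{charbound}.
\end{proof}

\section{The standard case}\label{sec:standard}

In this section and in the next one $C/G=\PP^1$, and $V$ is a faithful irreducible representation of $G$. We set $N:=N(G,V)$ and we denote by $x_1,\dots,x_n$ the local monodromies.

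\begin{say}\label{stdsetup}
We say that $V$ is \emph{of standard type} if there is a homomorphism $G\to S_m$, with $m\geq10$, such that $V=\Std\otimes U$, where $U$ is a representation of $G$ whose kernel maps onto a subgroup containing $A_m$. Let $H\subset G$ be the stabilizer of a point. Then $G=H\cdot\ker U$, so $U$ is irreducible for $H$ as well. Moreover $U\subset V|_H$ and $\Ind_H^GU=U\oplus V$. By \eqref{shapiro},
\begin{equation}\label{difference}
N=N(H,U)-N(G,U).
\end{equation}
If $N(G,U)=0$, the number of branch points cannot be bounded in terms of $N$, but we can replace $(G,V)$ by $(H,U)$. In the opposite case we have the following.
\end{say}

\begin{prop}\label{prop:standard}
Let $V=\Std\otimes U$ be of standard type, with $N(G,U)>0$. Set $u:=\dim U$. If $u\geq2$, assume that $m\geq13$ and that $\nu_U(x)\geq u/(m-1)$ for every $x\in G-\ker U$. Then $n\leq N+16$.
\end{prop}

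\begin{proof}
Let $Y:=C/H$, which is a cover of $\PP^1$ of degree $m$, and let $\gamma$ be its genus. Set
\[
I:=\{i:x_i\notin\ker U\},\qquad k:=|I|,\qquad n_0:=n-k .
\]
For $i\notin I$ the permutation $x_i$ is not trivial, since $V$ is faithful. So the Riemann--Hurwitz formula gives
\begin{equation}\label{rh}
\sum_{i\in I}\ind(x_i)\leq2m-2+2\gamma-n_0 .
\end{equation}
For $i\in I$ let $\nu_i:=\nu_U(x_i)$. Let $a_i$ be the sum of the numbers $\nu_U(x_i^\ell)$, where $\ell$ runs over the lengths of the cycles of $x_i$, fixed points included. The representation $U$ is not trivial, as $N(G,U)>0$. From \eqref{euler} and \eqref{difference} we get
\begin{equation}\label{Nformula}
N=2u\gamma+\sum_{i\in I}(a_i-\nu_i).
\end{equation}
We derive two bounds for $n$ from the hypothesis $N(G,U)>0$.

Let $o_i$ be the order of $x_i$ on $U$, and set $e:=\sum_{i\in I}(1-1/o_i)-2$. The curve $C/\ker U$ has positive genus, so $e\geq0$. At most $m/o_i$ cycles of $x_i$ have length divisible by $o_i$, and each of the others contributes at least $1$ to $a_i$. Hence $\ind(x_i)+a_i\geq m(1-1/o_i)$. Summing and using \eqref{rh}, we get $n_0+me\leq2\gamma-2+\sum a_i$. By \eqref{Nformula} and $\nu_i\leq u$ this yields
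\begin{equation}\label{first}
n\leq N-2+k(u+1)-2(u-1)\gamma-me .
\end{equation}

For the second bound we use the Hodge decomposition. Replacing $U$ by its conjugate if necessary, there is a non-zero $G$-invariant holomorphic $1$-form $\alpha$ on $C$ with values in $U$. Let $R$ be the part of the ramification divisor of $Y\to\PP^1$ lying over the branch points with $i\notin I$. Then $\deg R\geq n_0$. The form $\alpha$ descends to $C/\ker U$, which is unramified over these points. So above each of them $\alpha$ is a holomorphic multiple of $dz$, where $z$ is a local coordinate on $\PP^1$. It follows that $\psi\alpha$ is holomorphic for every $\psi\in H^0(Y,\mathcal O(R))$. Thus $\psi\alpha\in\HH(H,U)$. If $\psi\alpha$ is $G$-invariant, then $\psi$ comes from $\PP^1$. In that case $\psi$ is constant, since $R$ contains no full fibre. By \eqref{difference} and Riemann--Roch, $N\geq h^0(R)-1\geq n_0-\gamma$, that is
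\begin{equation}\label{second}
n\leq N+\gamma+k .
\end{equation}

If $u=1$, we have $me\geq4e\geq2k-8$, so \eqref{first} gives $n\leq N+6$.

Let $u\geq2$ and $k\leq7$. If $\gamma\geq k$, then \eqref{first} gives $n\leq N-2+k(3-u)\leq N+5$. If $\gamma<k$, then \eqref{second} gives $n\leq N+13$.

Finally let $u\geq2$ and $k\geq8$. Let $f_i$ be the number of fixed points of $x_i$. Since $m-f_i\leq2\ind(x_i)$, we deduce from \eqref{rh} that
\[
\sum_{i\in I}(m-f_i)\leq4(m-1)+4\gamma-2n_0 .
\]
In particular $f_i=0$ for at most $4+\gamma/3$ indices $i\in I$. Set $\kappa:=\max\{1/2,u/(m-1)\}$. Then $\kappa\leq u/4$, and $\kappa\leq\nu_i$ by assumption. As $a_i\geq f_i\nu_i$, we have $a_i-\nu_i\geq(f_i-1)\kappa$ if $f_i\geq1$, and $a_i-\nu_i\geq(f_i-1)\kappa-u$ if $f_i=0$. Substituting in \eqref{Nformula},
\begin{align*}
N&\geq2u\gamma-u\Big(4+\frac\gamma3\Big)+\kappa\big((k-4)(m-1)-4\gamma+2n_0\big)\\
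&=\Big(\frac{5u}3-4\kappa\Big)\gamma+4\big(\kappa(m-1)-u\big)+\kappa\big((k-8)(m-1)+2n_0\big).
\end{align*}
The first two terms are non-negative, and the third is at least $2\kappa(n-8)\geq n-8$.
\end{proof}

\section{The number of branch points}\label{sec:branch}

\begin{teo}\label{teo:branch}
Let $C/G=\PP^1$ and let $V$ be a faithful primitive representation of $G$. If $n>\max\{N+16,30\}$, then $V=\Std\otimes U$ is of standard type and $N(G,U)=0$.
\end{teo}

\begin{proof}
We have $n\geq31$ and $n\geq N+17$. Set $r:=\dim V$. Since $G\neq1$, formula \eqref{euler} reads
\begin{equation}\label{sum}
\sum_{i=1}^n\delta(x_i)=2+\frac Nr .
\end{equation}

Assume first that $G$ has no small element. Let $\nu_0$ be the minimum of the $\nu(x_i)$. Then $r<12\nu_0$ and $n\nu_0\leq N+2r$. If $\nu_0\geq2$, we get $n<24+N/2$. Together with $n\geq N+17$ this gives $N\leq13$ and $n\leq30$, which is excluded. So $\nu_0=1$, and $N+17\leq n\leq N+2r$ gives $r\geq9$.

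Let $R$ be the normal subgroup generated by the complex reflections in $G$. The representation $V|_R$ is isotypic and $R$ contains a reflection, so $V|_R$ is irreducible. By the Shephard--Todd classification \cite{ST}, either $R=S_{r+1}$ in its standard representation, or $R$ is one of the imprimitive groups $G(a,b,r)$ with $a\geq2$. In the second case the diagonal subgroup is the Fitting subgroup of $R$. It is then an abelian normal subgroup of $G$ which is not scalar, and this is impossible. So $R=S_{r+1}$. As $G$ acts on $R$ by inner automorphisms, $V=\Std\otimes U$ is of standard type with $\dim U=1$. Proposition \ref{prop:standard} gives $N(G,U)=0$.

From now on assume that $G$ has a small element. By Proposition \ref{prop:structure} there are light components. Choose one whose invariant $\tau$ is minimal. Let $W$ be its representation and $J$ its conjugacy class, and use the notation of \ref{omega}. By Proposition \ref{prop:structure}(2) we have $\tau\leq1/12$, so $m\geq13$, and
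\begin{equation}\label{minimal}
\delta(x)\geq\tau\qquad\text{for every }x\in G^+-\{1\}.
\end{equation}

Suppose that $|J|=1$ and $W=\Std$. Then $V=\Std\otimes U$ is of standard type, with $U=\Hom_{A_m}(\Std,V)$. If $x\in G$ acts on $U$ as $x_U$, then $1\otimes x_U$ belongs to $G^+$. As $\tau=1/(m-1)$, \eqref{minimal} shows that the hypothesis on $\nu_U$ in Proposition \ref{prop:standard} is satisfied. So again $N(G,U)=0$.

It remains to exclude that $|J|\geq2$ or $W\neq\Std$. Set $M:=|\Omega|=|J|m$ and $\nu:=\tau r$. We claim that in this case
\begin{equation}\label{three}
M\tau\geq2,\qquad \nu\geq12,\qquad \eta\leq\tfrac54\tau .
\end{equation}
If $W=\Std$ and $|J|\geq2$, then $\eta=\tau=1/(m-1)$ and $r\geq(m-1)^2$, so the claim is clear. If $W\neq\Std$, then $\tau\geq2/m$ by \ref{nonstd}. Hence $m\geq24$ and $\nu\geq m-3$. Moreover by Lemma \ref{lem:d}
\[
\frac1{m-1}+d\leq\frac1{m-1}+\frac{m(m-1)}{(m-2)(m-3)}\Big(\tau-\frac1{m-1}\Big)\leq\frac{m(m-1)}{(m-2)(m-3)}\,\tau\leq\frac54\tau .
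\]
This proves \eqref{three}.

Let $n_1$ be the number of indices $i$ with $\delta(x_i)\leq1/9$. For such an index, Proposition \ref{prop:structure}(1) gives $\tau\ind_\Omega(x_i)\leq\frac76\delta(x_i)$. Using \eqref{three} and \eqref{minimal} we obtain
\[
\frac{\ind_\Omega(x_i)}M\leq\frac7{12}\,\delta(x_i),\qquad\text{hence}\qquad\delta(x_i)\geq\frac{\ind_\Omega(x_i)}M+\frac5{12}\,\tau .
\]
For the other indices we use Lemma \ref{lem:index}. Since $G$ is transitive on $\Omega$, the Riemann--Hurwitz formula gives $\sum_i\ind_\Omega(x_i)\geq2M-2$. So by \eqref{sum} and \eqref{three}
\[
\frac Nr\geq(1-\eta)\Big(2-\frac2M\Big)+\frac5{12}\tau n_1-2\geq\Big(\frac5{12}n_1-\frac72\Big)\tau .
\]
Set $X:=N/\nu$, so that $N/r=\tau X$. We have just proved that $X\geq\frac5{12}n_1-\frac72$. On the other hand \eqref{sum} gives
\[
n-n_1\leq9(2+\tau X)\leq18+\tfrac34X .
\]
Eliminating $n_1$ we get $X\geq4(5n-132)/63$, and therefore
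\[
N\geq12X\geq\frac{16(5n-132)}{21}.
\]
For $n\geq31$ the right hand side is greater than $n-17$. This contradicts $n\geq N+17$.
\end{proof}

\section{Counting moduli}\label{sec:moduli}

In this section we prove Theorem \ref{main}.

\begin{proof}[Proof of (1)]
We argue by induction on $r=\dim V$. Replacing $G$ by $G/\ker V$ and $C$ by $C/\ker V$, we may assume that $V$ is faithful. Let $h$ be the genus of $C/G$ and $n$ the number of branch points of $C\to C/G$.

If $V$ is trivial, then $G=1$, $n=0$ and $N=2h$. If $r=1$ and $V$ is not trivial, then $G$ is cyclic and $N=2h-2+n$ by \eqref{euler}. In both cases (a) holds with $H=G$ and $K=1$.

Let $r\geq2$. If $h\geq1$, then \eqref{euler} gives $N\geq4(h-1)+n\geq3h-3+n$. If $h=0$ and $n\leq\max\{N+16,30\}$, then $n-3\leq\max\{N+13,27\}$. In both cases (b) holds with $H=G$ and $K=1$.

In the remaining case there are a subgroup $G'\subset G$ and an irreducible representation $U\subset V|_{G'}$ with $\dim U<r$ and $N(G',U)=N$. If $V$ is induced, this follows from \eqref{shapiro}. If $V$ is primitive, it follows from Theorem \ref{teo:branch} and \eqref{difference}. By induction the statement holds for $(G',U)$, with some subgroups $K\trianglelefteq H\subset G'$. As $U^K\subset V^K$, the same subgroups work for $(G,V)$.
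\end{proof}

\begin{proof}[Proof of (2)]
Let $P$ be simple of dimension $g$, and isogenous to the image of $\alpha\in\Z[G]$ in $JC$. We may assume that $G$ acts faithfully. The right ideal $\alpha\Q[G]$ is generated by an idempotent, which is a sum of orthogonal primitive idempotents. Since $P$ is simple, it is isogenous to the image of one of them, say $\epsilon$. Then $E:=\Q[G]\epsilon$ is an irreducible rational representation, and
\[
H_1(P,\Q)\cong\epsilon H_1(C,\Q)=\Hom_G(E,H_1(C,\Q))
\]
as Hodge structures. Let $V$ be an irreducible constituent of $E\otimes\C$. Its multiplicity satisfies $N\leq2g$.

Take $K\trianglelefteq H$ as in (1). Since $E^K\neq0$, the representation $E$ is a direct summand of $\Q[G/K]$. So $H_1(P,\Q)$ is a direct summand of the Hodge structure $H_1(C,\Q)^K=H_1(C/K,\Q)$. In other words, $P$ is an isogeny factor of $J(C/K)$.

The curve $C/H$, together with the $n$ branch points of $C/K\to C/H$, is defined over an algebraically closed field $\mathbf{k}\subset\C$ of transcendence degree at most $\max\{3h-3+n,1\}$. Covers of $C/H$ branched over these points are defined over $\mathbf{k}$, and so are the isogeny factors of their Jacobians. Thus $P$ is defined over $\mathbf{k}$. By (1) the transcendence degree is at most $\max\{3g,2g+13,27\}$, which equals $\max\{3g,2g+13\}$ for $g\geq7$.

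For $g\geq13$ this number is $3g$. The Prym varieties of \'etale double covers of curves of genus $g+1$ form a locus of dimension $3g$ in $\A_g$ \cite{FS}. Its closure contains the Jacobian locus \cite{Bea}, so its very general member is simple. Hence the bound is attained.
\end{proof}

\begin{proof}[Proof of (3)]
For $g\leq6$ the statement follows from the results of Wirtinger and of \cite{ADFIO} recalled in the Introduction. The very general principally polarized abelian variety of dimension $g$ is simple, and any field of definition has transcendence degree at least $g(g+1)/2$. For $g\geq7$ this is greater than $\max\{3g,2g+13\}$, so we conclude by (2).
\end{proof}

\begin{say}\label{domains}
In a family of curves with a $G$-action, for instance in the families of \cite{GT}, the spaces $\HH(G,V)$ form a polarized complex variation of Hodge structure of rank $N$. Its \emph{period domain} depends on the type of $V$, as follows.
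\begin{enumerate}
\item[i)] If $V$ is orthogonal, it is the Siegel space of dimension $N(N+2)/8$.
\item[ii)] If $V$ is symplectic, it is the symmetric space of $\operatorname{SO}^*(N)$, of dimension $N(N-2)/8$.
\item[iii)] If $V$ is not self-dual, it is the symmetric space of $\operatorname{U}(p,q)$, of dimension $pq$, where $p$ and $q=N-p$ are the Hodge numbers.
\end{enumerate}
\end{say}

\begin{proof}[Proof of (4)]
We work over a small contractible open subset of the base, where the topological type of the action is constant. Take $K\trianglelefteq H$ as in (1). Since $V^K\neq0$, the variation $\HH(G,V)$ is the image of a constant idempotent acting on $H^1(C/K,\C)$ and preserving the Hodge decomposition. The curve $C/K$ is determined by the $n$-pointed curve $C/H$ and by topological data. So the period map factors through the Teichm\"uller space of type $(h,n)$, which has dimension at most $\max\{3h-3+n,1\}$. The bound on the rank follows from (1).

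Let $N\geq18$. In cases i) and ii) of \ref{domains}, and in case iii) with $p,q\geq2$, the period domain has dimension at least $2N-4$. This is greater than $\max\{3N/2,N+13,27\}$. So the period map can be dominant only in case iii) with $\min\{p,q\}\leq1$.
\end{proof}

\end{document}
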